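\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\del}{\mathrm{del}}
\newcommand{\Scan}{\mathbf{Scan}}
\newcommand{\Report}{\mathbf{Report}}
\newcommand{\Inspect}{\mathbf{Inspect}}

\begin{document}
\title{Local Computation of Maximal Independent Sets:\\ Logarithmic Space and a Superquadratic Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A local computation algorithm for maximal independent set (MIS) decides whether a given vertex lies in a fixed MIS while reading only a small part of the graph. For graphs with $n$ vertices and maximum degree $d$, Rubinfeld, Tamir, Vardi and Xie achieved time $d^{O(d\log d)}\log n$ and space $O(n)$. Ghaffari made both polynomial in $d$ and $\log n$.

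We remove the dependence of the space on the degree. For every $d$, our algorithm takes time $(d\log n)^{O(1)}$, uses $O(\log n)$ bits of memory, and reads a random tape of $O(\log^3 n)$ bits. We also prove that every query oblivious algorithm with error $1/n$ needs $\Omega(d^{5/2}/\log^3 d)$ probes, whatever its space. Ghaffari asked whether the dependence on $d$ can be made linear or quadratic; it cannot.
\end{abstract}

\section{Introduction}
When a graph is too large to be read, one may still want access to a maximal independent set of it, one vertex at a time. Rubinfeld, Tamir, Vardi and Xie~\cite{RTVX} introduced local computation algorithms (LCAs) for such tasks and measured them by time, space and error probability. Their main theorem on MIS gives time $d^{O(d\log d)}\log n$, space $O(n)$ and error $1/n$. In this paper we ask how far the first two parameters can be improved.

For space we reach the limit. A constant number of machine words suffices for every degree, while the time stays polynomial in $d$ and $\log n$. Even if the random tape is counted as space, the total is $O(\log^3 n)$ bits, against $(d\log n)^{O(1)}$ in the algorithm of Ghaffari~\cite{Gha22}. Our algorithm simulates a distributed process recursively. A direct simulation would store a vertex at each level of the recursion. We keep a single vertex, and each level stores only a short \emph{ticket} that lets it walk back. Some tickets are long, and the main step of the analysis bounds their total length on every branch of the recursion.

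For time we prove a lower bound of $d^{5/2}$, up to logarithmic factors. We construct random graphs with a hidden parameter $\theta$ in which all maximal independent sets have almost the same size. As a function of $\theta$, this size has a sharp corner. An algorithm needs about $d^2$ samples of a $\theta$-biased coin to reproduce the corner, and each sample costs about $\sqrt d$ probes.

\subsection{Related work}
Alon, Rubinfeld, Vardi and Xie~\cite{ARVX} used limited independence to obtain polylogarithmic space for constant $d$. Reingold and Vardi~\cite{RV} reduced the dependence of time and space on the degree to $2^{O(d)}$, and Levi, Rubinfeld and Yodpinyanee~\cite{LRY} to $2^{O(\log^3 d)}$. Even, Medina and Ron~\cite{EMR} gave a deterministic algorithm with $O(\log^* n)$ probes for constant $d$. Following~\cite{Gha16,GU}, Ghaffari~\cite{Gha22} obtained $d^{O(1)}\log n$ probes, and a version with $(d\log n)^{O(1)}$ probes and random bits. He asked whether a linear or quadratic dependence on $d$ is possible.

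For a \emph{random} query vertex, $O(d^2)$ expected probes suffice by the analysis of the random greedy algorithm in~\cite{YYI}. The cost of that particular algorithm at a worst-case vertex is studied in~\cite{KMNT,DMMR}. For arbitrary LCAs, a lower bound of $\Omega(d)$ follows from Parnas and Ron~\cite{PR}, as noted in~\cite{LRY}. Superpolynomial bounds are known for non-adaptive LCAs~\cite{ABGS}.

We build on several earlier ideas. The two-phase plan is that of~\cite{RTVX}, after Beck~\cite{Beck}. The doubling and halving of probabilities comes from~\cite{Gha16}. Gradually refined lists of relevant neighbors, and vertices that sleep when a list is too long, come from~\cite{GU,Gha22}. Moving a single vertex register reversibly is inspired by Reingold~\cite{Rei}. The lower bound combines a birthday argument, as in~\cite{GR}, with the poor approximability of $|x|$ by polynomials, which has been used in statistical estimation~\cite{LNS}.

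\subsection{Organization}
Sections~\ref{sec:model} and~\ref{sec:prelim} contain the model and the tools that we cite. The algorithm is in Section~\ref{sec:mis}. The lower bound is in Section~\ref{sec:lb}, which can be read independently.

\section{The Model}\label{sec:model}
The input is a simple graph $G=(V,E)$ with $V=\{1,\dots,n\}$ and maximum degree at most $d$, where $2\le d\le n$. A \emph{probe} names any vertex and asks for its degree or for the $i$th entry of its adjacency list. We call $i$ a \emph{port}.

\begin{definition}[\cite{RTVX}]
A $(t,s,\delta)$-LCA for MIS answers queries ``is $v$ in the set?'' in time $t$ each, using a read-only random tape and a memory of size $s$. With probability at least $1-\delta$, all its answers agree with one MIS of $G$. It is \emph{query oblivious} if the answer for $v$ depends only on $v$, the input and the random tape.
\end{definition}

We measure memory in bits and state the length of the tape separately. The MIS algorithm of~\cite{RTVX} is query oblivious. A lower bound that ignores space must assume this property, since otherwise one can run the greedy algorithm in the order of the queries.

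\section{Preliminaries}\label{sec:prelim}
Logarithms are binary, implied constants are absolute, and $n$ is large. We write $N(v)$ for the set of neighbors of $v$, and $N^+(v)=N(v)\cup\{v\}$.

\begin{fact}[\cite{BR}]\label{f:br}
Let $j\ge4$ be even. If $S$ is a sum of $j$-wise independent $[0,1]$-valued variables and has mean $\mu$, then $\Pr[|S-\mu|\ge x]\le 8\big((j\mu+j^2)/x^2\big)^{j/2}$ for all $x>0$.
\end{fact}

\begin{fact}[\cite{Ber}]\label{f:bern}
Every polynomial $P$ of degree at most $D\ge 1$ has $\max_{|x|\le1}\big|P(x)-|x|\big|=\Omega(1/D)$.
\end{fact}

A random polynomial of degree less than $k$ over $GF(2^\lambda)$, where $2^\lambda\ge n$, gives the vertices $k$-wise independent uniform $\lambda$-bit strings. It occupies $k\lambda$ bits of tape and is evaluated by Horner's rule with $O(\lambda+\log k)$ bits of memory. We take $\lambda=2\cdot3^j$, for which $x^\lambda+x^{\lambda/2}+1$ is irreducible.

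\section{Maximal Independent Set in Logarithmic Space}\label{sec:mis}
\subsection{Overview of the algorithm}
We define a distributed process that builds an independent set, and show how to simulate $T=O(\log n)$ rounds of it at one vertex in time $2^{O(T)}(d\log n)^{O(1)}$ with $O(\log n)$ bits. Phase 1 runs the process for $O(\log d)$ rounds, after which the undominated vertices form small clusters. Phase 2 runs the same process on the cluster of the query vertex until a run dominates the whole cluster. This gives the following theorem.

\begin{theorem}\label{thm:main}
For graphs with $n$ vertices and maximum degree at most $d$, there is a query oblivious $\big((d\log n)^{O(1)},\,O(\log n),\,1/n\big)$-LCA for MIS. Its random tape has $O(\log^3 n)$ bits. It stores nothing between queries, so queries can be answered in parallel.
\end{theorem}

\subsection{The distributed process}
Let $T=O(\log n)$, and let $k\ge T$ be a sufficiently large multiple of $\lceil\log n\rceil$. In round $t=1,\dots,T$, each vertex has a \emph{label} $\rho_t(v)$, a uniform multiple of $2^{-T-10}$ in $[0,1)$. Different rounds are independent, and the labels of one round are $k$-wise independent. A round thus needs $O(\log^2n)$ random bits.

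Each vertex has a probability $p_t(v)$, determined by the rounds before $t$. It is a power of two, starts at $p_1(v)=1$, and changes by a factor of at most $2$ per round. Put $K=2^{10}$ and $\epsilon=2^{-10}$. In round $t$, a vertex $v$ is \emph{marked} if $\rho_t(v)<p_t(v)$, and it \emph{bids} if $\rho_t(v)<\epsilon p_t(v)$.

For $1\le r\le t$, call $v$ an \emph{$(r,t)$-candidate} if $\rho_t(v)<2^{t-r}p_r(v)$. Let $A[r,t]$ be the set of vertices that are $(r,\tau)$-candidates for some $\tau\in[r,t]$. For $r\le0$ let $A[r,t]=V$. Since $p_r\le2p_{r-1}$, enlarging the interval $[r,t]$ can only enlarge $A[r,t]$. For $t,m\ge0$, define the \emph{list of lag $m$} and the \emph{backlog} of $v$ by
\[
L_t^m(v)=N(v)\cap A[t-m,t],\qquad \Lambda_t(v)=\max_{m\ge0}16^{-m}|L_t^m(v)|.
\]
Lists are ordered by port. A vertex $v$ is \emph{free} in round $t$ if no vertex of $N^+(v)$ joined the independent set in an earlier round.

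\begin{center}\fbox{\begin{minipage}{5.6in}\small
\textsc{Round $t$ at vertex $v$}
\begin{enumerate}
\item $v$ \emph{joins} if it is free, $\Lambda_t(v)\le K$, it bids, and no neighbor bids.
\item If $v$ is free and $\Lambda_t(v)<1$, it \emph{raises}: $p_{t+1}(v)=\min\{1,2p_t(v)\}$.\\ Otherwise $p_{t+1}(v)=p_t(v)/2$.
\end{enumerate}
\end{minipage}}\end{center}

The vertices that join form an independent set. A vertex \emph{survives} if it is still free after round $T$. Let $M_t(v)=|L^0_t(v)|$ be the number of marked neighbors of $v$, and put
\[
D_t(v)=\sum_{u\in N(v)}p_t(u),\qquad
X_t(v)=\sum_{r=1}^t8^{r-t}\,\big|\{u\in N(v): u\text{ is an $(r,t)$-candidate}\}\big|.
\]
Each neighbor contributes less than $2$ to $X_t(v)$. From the definitions and $p_r\le2^{t-r}p_t$ we get
\begin{equation}\label{eq:basic}
\frac{\Lambda_{t-1}(v)}{16}\le\Lambda_t(v)\le\frac{\Lambda_{t-1}(v)}{16}+X_t(v),
\qquad \E[X_t(v)\mid\text{earlier rounds}]\le2D_t(v).
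\end{equation}

\begin{lemma}\label{lem:progress}
There is a constant $c>0$ with the following property. If $S$ is a set of at most $k/2$ vertices at pairwise distance at least $5$, then all of $S$ survives with probability at most $(2000\,d\,e^{-cT})^{|S|}$.
\end{lemma}

\begin{proof}
Let $\gamma=10^{-3}$, $w=10^{-5}$ and $a=\epsilon w/8$. Define
\[
U_t(v)=D_t(v)+\gamma\big(1+\Lambda_{t-1}(v)\big),\qquad Q_t(v)=U_t(v)/\sqrt{p_t(v)}.
\]
Let $\Phi_t(v)=Q_t(v)^a$ if $v$ is free in round $t$, and $\Phi_t(v)=0$ otherwise.

Condition on the rounds before $t$ and fix a free vertex $v$. Call a function \emph{quadratic} if it is a sum of terms that each depend on at most two round-$t$ labels, both of vertices within distance $2$ of $v$. We show that $\Phi_{t+1}(v)/\Phi_t(v)$ is bounded above by a quadratic function of mean at most $1-a/10$.

Write $U,D,X$ for $U_t(v),D_t(v),X_t(v)$, and let $R=Q_{t+1}(v)/Q_t(v)$. We always have
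\[
R^a\le1-a+aR,\qquad R\le\sqrt2\,U_{t+1}(v)/U,\qquad U_{t+1}(v)\le2U+\gamma X.
\]
Call $u$ \emph{ready} if it is free, $D_t(u)\le100$ and $\Lambda_{t-1}(u)<16$.

\emph{Case 1: the ready vertices of $N^+(v)$ have total probability at least $w$.} Choose a set $B$ of them with total probability in $[w,2]$. Let $b_u$ indicate that $u$ bids, and put
\[
Z=\sum_{u\in B}b_u\Big(1-\sum_{u'\in(B\cup N(u))\setminus\{u\}}b_{u'}-\frac{X_t(u)}{K-1}\Big).
\]
If $Z>0$, then exactly one $u\in B$ bids, no neighbor of $u$ bids, and $X_t(u)<K-1$. In that event $Z\le1$, and $u$ joins by~\eqref{eq:basic}. By pairwise independence, $\E Z\ge\epsilon w(1-102\epsilon-200/1023)\ge\epsilon w/2$. Hence $\Phi_{t+1}(v)/\Phi_t(v)\le1-Z+a\sqrt2(2+\gamma X/U)$, and the right side has mean at most $1-4a+3a$.

Suppose that Case 1 fails. A vertex $u$ that raises without being ready has $D_t(u)>100$ and $M_t(u)=0$. So $U_{t+1}(v)$ is at most the quadratic function
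\[
U^*=\frac D2+\frac{3w}2+\frac32\sum_{\substack{u\in N(v)\\ D_t(u)>100}}p_t(u)\Big(1-\frac{M_t(u)}{D_t(u)}\Big)^2+\gamma\Big(1+\frac{\Lambda_{t-1}(v)}{16}+X\Big).
\]
Each square has mean at most $1/100$. Therefore $\E U^*\le1.015\gamma+0.52(U-\gamma)\le0.52U+\gamma/2$.

\emph{Case 2: Case 1 fails and $U\ge10\gamma$.} Then $R\le\sqrt2\,U^*/U$, which has mean at most $0.57\sqrt2<0.9$.

\emph{Case 3: Case 1 fails and $U<10\gamma$.} Then $D<9\gamma$ and $\Lambda_{t-1}(v)<9$. So $v$ is ready, and hence $p_t(v)<w$. By~\eqref{eq:basic}, its probability doubles unless $X\ge7/16$. Thus
\[
R\le\frac{U_{t+1}(v)}{U}\cdot\frac{1+3X}{\sqrt2}\le\frac{U^*/U+3X(2+X)}{\sqrt2}.
\]
Here $\E X\le0.018$ and $\E X^2\le2\E X+(\E X)^2\le0.037$, so the mean is at most $(1.02+0.22)/\sqrt2<0.9$.

In Cases 2 and 3, the inequality $R^a\le1-a+aR$ now gives the required bound.

The bounds for different $v\in S$ are nonnegative and use disjoint sets of labels. Each term of their product uses at most $k$ labels, so the mean of the product is the product of the means. By induction, $\E\prod_{v\in S}\Phi_{T+1}(v)\le\big(2d(1-a/10)^T\big)^{|S|}$. A survivor has $\Phi_{T+1}(v)\ge\gamma$, and Markov's inequality finishes the proof.
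\end{proof}

\subsection{Simulating the process with one vertex register}\label{sec:sim}
Call $L_t^m(v)$ \emph{short} if it has at most $K16^m$ entries. A position in a short list takes $O(m+1)$ bits. The \emph{delay} $\del_t(v)$ is the least $\ell\ge0$ such that $L^m_t(v)$ is short for all $m\ge\ell$. For $m\ge t$ the list is all of $N(v)$, and a position in it is a port.

The \emph{report} of $v$ for round $s$ is ``asleep'' if $\Lambda_s(v)>K$. Otherwise it consists of three bits: whether $\Lambda_s(v)<1$, whether a neighbor joined before round $s$, and whether a neighbor bids in round $s$. The labels of $v$ and its first $r$ reports determine $p_1(v),\dots,p_{r+1}(v)$, and they determine in which of the first $r$ rounds, if any, $v$ joined.

We use three mutually recursive procedures. Each acts on the vertex held in one global register, and restores the register before returning.

\medskip\noindent
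$\Inspect(s,r)$, for $0\le r<s$, may be called at any vertex $u$. For $j=1,\dots,r$ it does the following. Using the first $j-1$ reports of $u$, it tests whether $u\in A[j,s]$, and stops if not. Otherwise it discards those reports and computes the reports of rounds $s'=j,j-1,\dots,1$, in this order, by calling $\Report(s,s')$. At the end it can decide whether $u\in A[i,s]$ for every $i\le r+1$. It can also decide whether $u$ joined in round $r$ and, if $r=s-1$, whether $u$ bids in round $s$. Indeed, each of these two events implies $u\in A[r,s]$.

\medskip\noindent
$\Report(t,s)$, for $s\le t$, may be called at a vertex $v\in A[s,t]$, and returns its report for round $s$. For $\ell=s,s-1,\dots,1$ it calls $\Scan(t,s,\ell)$ to count $L_s^\ell(v)$ and to learn whether a neighbor joined in round $s-\ell$. The last call also counts $L_s^0(v)$ and looks for bids. As soon as a list is not short, the procedure returns ``asleep''.

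\medskip\noindent
$\Scan(t,s,\ell)$, for $s\le t$ and $\ell\ge1$, runs through $L_s^{2\ell}(v)$ and inspects every entry. With a constant number of counters it can do the tasks just listed. It can also convert the position of a vertex between any two of the lists $L_s^\ell(v),\dots,L_s^{2\ell}(v)$ that contain it. Put $r=s-\ell$. If $r\le0$, no reports are needed, and the work is done directly in a shared scratch area of $O(\log n)$ bits. From now on a \emph{scan} means a call with $r\ge1$. Its preconditions are
\begin{equation}\label{eq:pre}
v\in A[r,t]\qquad\text{and}\qquad\del_s(v)\le\ell+1.
\end{equation}
In particular, its counters have $O(\ell)$ bits.

\begin{center}\fbox{\begin{minipage}{5.9in}\small
$\Scan(t,s,\ell)$ at $v$, where $r=s-\ell\ge1$\\[2pt]
Count $L_s^{2\ell}(v)$ by calling $\Scan(t,s,2\ell)$. For each position in this list:
\begin{enumerate}
\item Convert the position to a port by calling $\Scan(t,s,2\ell),\Scan(t,s,4\ell),\dots$ in turn.
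\item Move the register to the neighbor $u$ at that port, and keep only the port of $v$ at $u$.
\item Let $m$ be the least integer with $m\ge\max\{t,2(t-r)\}$ and $\deg u\le K16^m$. While $m>2(t-r)$ and $L_t^{m-1}(u)$ is short, replace the position of $v$ by its position in $L_t^{m-1}(u)$ and decrease $m$ by one. The test and the conversion use $\Scan(t,t,m-1)$. The final $m$ and position form the \emph{ticket}.
\item Call $\Inspect(s,r)$ and update the counters.
\item Convert the ticket back to a port by calling $\Scan(t,t,m),\Scan(t,t,m+1),\dots$ in turn, and move the register back to $v$.
\end{enumerate}
\end{minipage}}\end{center}

All calls satisfy~\eqref{eq:pre}. The condition on the delay holds because the longer lags have already been checked. In Steps 3 and 5, every lag $m$ that occurs has $t-m\le2r-t\le s-2\ell$, so both $u$ and $v$ lie in $A[t-m,t]$. The other membership conditions follow directly from the monotonicity of $A$. The ticket has $m=\max\{2(t-r),\del_t(u)\}$ and occupies $O(m)$ bits.

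Give a scan the weight $t+s+2r$, which lies in $[1,4T]$. A \emph{child} is a scan that it calls, either directly or through $\Inspect$ and $\Report$. Let the child have lag $\ell'$ and $r$-value $r'$, and let $\eta$ be the decrease in weight. There are three types of children:
\[
\begin{array}{llll}
\text{(a) at }v: & \Scan(t,s,\ell'), & \ell'\ge2\ell, & \eta=2(\ell'-\ell)\ge\ell';\\[2pt]
\text{(b) at }u: & \Scan(t,t,\ell'), & \ell'\ge2(t-r), & \eta\ge2\ell'-3(t-r)\ge\ell'/2=(t-r')/2;\\[2pt]
\text{(c) at }u: & \Scan(s,s',\ell'), & r'<s'\le r, & \eta=t-s'+2(r-r')\ge t-r'.
\end{array}
\]
The weight always decreases, so the procedures terminate and are correct by induction.

\begin{claim}\label{cl:time}
A scan takes time $2^{O(T)}(d\log n)^{O(1)}$. Its stack occupies $O(T)$ bits, apart from the tickets held during children of type (c).
\end{claim}

\begin{proof}
For all three types, $\ell,\ell'\le2\eta$. For (b) and (c), also $t-r'\le2\eta$. So a scan has $2^{O(\eta)}$ children with decrease $\eta$. There are at most $2^{4T}$ sequences of decreases with sum at most $4T$. Hence the recursion tree has $2^{O(T)}$ nodes, which gives the time bound.

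Keep the current parameters in global variables, and push only the differences needed to restore them. These differences and the counters take $O(\eta)$ bits. During a child of type (a) or (b), we also hold a position in a short list of lag at most $2\ell'$. During a child of type (c), we also hold the ticket, the number $r-j$, at most $r-s'$ reports and a few flags. Apart from the ticket this is again $O(\eta)$ bits, and the decreases along a stack sum to at most $4T$.
\end{proof}

\subsection{The total length of the tickets}
A ticket is long only when some list differs greatly from its expected size. We measure this by
\[
Y_t(u)=\max\Big\{1,\ \frac{X_t(u)}{1+D_t(u)},\ \frac{D_t(u)}{1+M_t(u)}\Big\}.
\]
For an interval $W$ of rounds, let $Y_W(u)=\max_{t\in W}Y_t(u)$, and let $|W|$ be the number of rounds in $W$.

\begin{definition}
A \emph{chain} is a walk $v_0,\dots,v_h$ in $G$ with intervals $W_0,\dots,W_h\subseteq[1,T]$, whose left ends we denote by $r_i$, such that:
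\begin{enumerate}
\item $r_i<r_{i-1}\in W_i$ for $i\ge1$, and $\sum_i|W_i|\le13T$;
\item $v_i$ is an $(r_i,\tau_i)$-candidate for some $\tau_i\in W_i$;
\item $D_\tau(v_i)\le2^{16|W_i|}\,Y_{W_i}(v_i)$ for all $\tau\in W_i$.
\end{enumerate}
Its \emph{excess} is $\sum_i\log Y_{W_i}(v_i)$.
\end{definition}

\begin{claim}\label{cl:chain}
At any moment, the stack occupies $O(T+x)$ bits, where $x$ is the excess of some chain.
\end{claim}

\begin{proof}
Split the stack of scans before every child of type (b) or (c). The scans in the $i$th part run at one vertex $v_i$ and share their first parameter $t_i$. Let the first of them be $\Scan(t_i,s_i,\ell_i)$. Put $r_i=s_i-\ell_i$ and $W_i=[r_i,t_{i-1}]$, where $t_{-1}=t_0$.

The table above gives $|W_i|\le3\eta$ for $i\ge1$, where $\eta$ is the decrease at this child. Condition 1 follows. Condition 2 follows from~\eqref{eq:pre}. Also by~\eqref{eq:pre}, $M_{s_i}(v_i)\le K16^{\ell_i+1}\le K16^{|W_i|}$. Since $D_{s_i}\le Y_{s_i}(1+M_{s_i})$ and $D$ changes by a factor of at most $2$ per round, condition 3 holds.

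Now suppose that the $i$th part begins with a child of type (c). Write $u=v_i$, $t=t_{i-1}$ and $W=W_i$. For $m\ge|W|$ we have $m-(t-s_i)\ge\ell_i+1$, and $t>s_i$. Hence
\[
|L_t^m(u)|\le\big|L_{s_i}^{m-(t-s_i)}(u)\big|+8^m\sum_{\tau=s_i+1}^tX_\tau(u)\le K16^{m-1}+8^m\,2^{O(|W|)}\,Y_W(u)^2.
\]
The last step uses $X_\tau\le Y_\tau(1+D_\tau)$ and condition 3. So $\del_t(u)=O(|W|+\log Y_W(u))$, and the length of the ticket obeys the same bound. Sum over $i$ and apply Claim~\ref{cl:time}.
\end{proof}

\begin{claim}\label{cl:tail}
Condition on the rounds before $t$ and on the round-$t$ labels of $f$ vertices. For every $u$ and $1\le y\le k$, we have $\Pr[Y_t(u)\ge y]\le64\cdot2^{f-y/32}$.
\end{claim}

\begin{proof}
We may assume $y\ge128$ and $f\le y/8$. Let $j$ be the largest even integer with $j\le y/32$. The remaining labels are $j$-wise independent. Write $D=D_t(u)$.

Let $S$ be half the contribution of the remaining labels to $X_t(u)$. Its mean is at most $D$. If $X_t(u)\ge y(1+D)$, then $S$ exceeds its mean by at least $y(1+D)/4$.

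Let $S'$ be the contribution of the remaining labels to $M_t(u)$. Its mean lies in $[D-f,D]$. If $D\ge y(1+M_t(u))$, then $D\ge y$ and $S'$ is below its mean by at least $D/2$.

By Fact~\ref{f:br}, each of the two events has probability at most $8\cdot2^{-j}$.
\end{proof}

The recursion runs backwards in time, and its shape depends on all the labels. To take a union bound over chains, we generate them forwards in time by a random walk.

\begin{lemma}\label{lem:excess}
With probability at least $1-n^{-3}$, every chain has excess $O(\log n)$.
\end{lemma}

\begin{proof}
By Claim~\ref{cl:tail} and the choice of $k$, all $Y_t(u)$ are below $k$ with probability at least $1-n^{-4}$. So we consider only chains with all $Y_{W_i}(v_i)<k$.

The \emph{pattern} of a chain records the intervals $W_i$, the rounds $\tau_i$, the integers $b_i=\lfloor\log Y_{W_i}(v_i)\rfloor$, rounds $\sigma_i\in W_i$ at which $Y_{W_i}(v_i)$ is attained, and which of the pairs $(v_i,\tau_i)$ are equal. If the pairs with indices $i<i'$ are equal, then $i'-i\le r_i-r_{i'}\le\tau_{i'}-r_{i'}<|W_{i'}|$. The equalities can therefore be specified in at most $\prod_i|W_i|\le2^{13T}$ ways. It follows that there are $2^{O(T)+b}$ patterns with $\sum_ib_i=b$. Fix one.

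Run the process together with the following walk, which uses its own coins. Choose $v_h$ uniformly at the start. For $i=h-1,\dots,0$, choose $v_i$ just before round $r_i$. If the pattern equates pair $i$ with a pair of larger index, copy that vertex. Otherwise choose $v_i\in N(v_{i+1})$ with probability $p_{r_i}(v_i)/D_{r_i}(v_{i+1})$; the walk fails if there is no neighbor. Let $F$ be the set of indices of this second kind, and put $q_i=2^{\tau_i-r_i}p_{r_i}(v_i)$. Let $Z=\prod_{i\in F}q_i^{-1}$ if the walk is a chain with the given pattern, and $Z=0$ otherwise.

Suppose that the labels admit a chain with this pattern. The walk selects it with probability at least $n^{-1}\prod_{i\in F}p_{r_i}(v_i)/D_{r_i}(v_{i+1})$. Since $r_i\in W_{i+1}$, condition 3 gives
\begin{equation}\label{eq:low}
\E[Z\mid\text{labels}]\ge n^{-1}2^{-O(T)-b}.
\end{equation}

For an upper bound on $\E Z$, let $f_t$ be the number of indices $i$ with $\tau_i=t$ or $\sigma_i=t$. Let $B_t$ be the largest $b_i$ with $\sigma_i=t$, or $0$ if there is none. These $f_t\le T\le k$ vertices are chosen before round $t$. For $Z\neq0$, the $v_i$ with $i\in F$ and $\tau_i=t$ must be distinct, and each must be an $(r_i,t)$-candidate. Given the past, this has probability at most the product of their $q_i$. Given their labels as well, Claim~\ref{cl:tail} bounds the probability that the vertex defining $B_t$ has $Y_t\ge2^{B_t}$. Taking expectations one round at a time, we get
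\[
\E Z\le\prod_{t=1}^T64\cdot2^{f_t-2^{B_t}/32}.
\]
The intervals counted by $f_t$ all contain $t$ and have distinct left ends, so their total length is at least $f_t^2/2$. Hence $\sum_tf_t^2\le4\sum_i|W_i|=O(T)$, and
\[
b\le\sum_tf_tB_t\le O(T)+\sum_tB_t^2.
\]
As $2^B/32\ge3B^2-O(1)$, this gives $\E Z\le2^{O(T)-3b}$.

By~\eqref{eq:low}, a chain with the given pattern exists with probability at most $n2^{O(T)-2b}$. A chain with $\sum_ib_i=b$ therefore exists with probability at most $n2^{O(T)-b}$. The sum of these bounds over $b\ge C\log n$ is at most $n^{-4}$ for a large constant $C$. Finally, the excess of a chain is at most $b+T$.
\end{proof}

\begin{corollary}\label{cor:sim}
There is a procedure that decides whether a given vertex joins, and whether it survives, in time $2^{O(T)}(d\log n)^{O(1)}$ with $O(\log n)$ bits. It may return ``Fail'', but with probability at least $1-n^{-3}$ it fails at no vertex.
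\end{corollary}

\begin{proof}
To obtain the reports of an arbitrary vertex $v$, store $v$ outside the stack and run $\Inspect(s,r)$ at its neighbors for the required $r<s\le T$. Do this for every vertex of $N^+(v)$ in turn. Fail if the stack exceeds the bound of Claim~\ref{cl:chain} and Lemma~\ref{lem:excess}.
\end{proof}

\subsection{Phase 1: finding the cluster}
Run the process for $T=O(\log d)$ rounds, with $T$ chosen so that $2000\,de^{-cT}\le(2d)^{-17}$. If the query vertex $v$ does not survive, answer whether it joined. Otherwise we find its \emph{cluster}. This is its component in the graph that connects two survivors when their distance in $G$ is at most $4$.

Start with $S=\{v\}$, and call a survivor \emph{covered} if it is within distance $4$ of $S$. While some uncovered survivor is within distance $4$ of a covered one, add it to $S$. Fail if $|S|$ reaches $\kappa=\lceil3\log n/\log(2d)\rceil$. If the loop ends, the covered survivors are exactly the cluster of $v$, and there are at most $\nu=\kappa d^5$ of them.

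The vertices of $S$ are at pairwise distance at least $5$, and each new one is within distance $8$ of an earlier one. So $S$ can be stored as a closed walk from $v$ of length at most $16(|S|-1)$, written as a sequence of ports with the members of $S$ flagged. This takes $O(\kappa\log d)=O(\log n)$ bits. From the walk we can enumerate the covered survivors, with repetitions, and test coverage, in time $(d\log n)^{O(1)}$.

The same encoding shows that at most $n(2d)^{16\kappa}$ sets of size $\kappa$ can arise. By Lemma~\ref{lem:progress}, the probability that one of them survives entirely is at most $n(2d)^{-\kappa}\le n^{-2}$.

\subsection{Phase 2: completing the cluster}
Let $G'$ be the subgraph induced by the survivors. A probe to $G'$ can be answered by Corollary~\ref{cor:sim} in a separate area of $O(\log n)$ bits. Choose $T'=O(\log\nu)$ with $2000\,de^{-cT'}\le\nu^{-2}$. Consider $J=\lceil3\log n/\log\nu\rceil$ runs of the process on $G'$, each with $T'$ rounds and fresh labels. Find the first run in which no vertex of the cluster of $v$ survives, and answer whether $v$ joined in that run. Fail if there is no such run.

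\begin{proof}[Proof of Theorem~\ref{thm:main}]
A cluster is a union of components of $G'$, and all its vertices select the same run. That run gives an MIS of the cluster. So if no query fails, the answers describe an MIS of $G$.

By Lemma~\ref{lem:progress} for single vertices, a run leaves a survivor in a given cluster of size at most $\nu$ with probability at most $1/\nu$. All $J$ runs do so with probability at most $n^{-3}$. The total probability of failure is at most $n^{-2}+n\cdot n^{-3}+(J+1)n^{-3}\le1/n$.

Both $2^T$ and $2^{T'}$ are $(d\log n)^{O(1)}$, which bounds the time. The memory consists of a constant number of areas of $O(\log n)$ bits. The tape holds the labels of $T+JT'=O(\log n)$ rounds, which is $O(\log^3n)$ bits.
\end{proof}

The same bounds follow for maximal matching, by passing to the line graph, and for $(d+1)$-coloring, by Luby's reduction~\cite{Lub}. Coloring the square of $G$ then gives the radio broadcast schedules of~\cite{RTVX} with $d^2+1$ rounds. In each case the adjacency lists of the auxiliary graph can be produced in time $(d\log n)^{O(1)}$ with $O(\log n)$ bits.

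\section{A Lower Bound on the Number of Probes}\label{sec:lb}
\subsection{Our main result}
Unlike the space, the time must grow with the degree, and faster than quadratically.

\begin{theorem}\label{thm:lb}
Let $d$ be sufficiently large and $n\ge d^{20}$. Every query oblivious LCA for MIS with error at most $1/n$, on graphs with $n$ vertices and maximum degree at most $d$, makes $\Omega(d^{5/2}/\log^3d)$ probes on some query.
\end{theorem}

Taking $n=d^{20}$ rules out time $d^{\alpha}\log^{O(1)}n$ for every $\alpha<5/2$.

Fix an algorithm that makes at most $q$ probes per query, and let $g=\lfloor(d+2)/6\rfloor$. We may assume that $q\le g^3$. By setting aside fewer than $12g$ isolated vertices, we may also assume that $12g$ divides $n$.

\subsection{The graphs}
A \emph{group} consists of $g$ places. A \emph{ring} is a cyclic sequence of three or four groups. Two distinct places are adjacent if they lie in the same group or in consecutive groups of a ring. For both ring lengths, a place has $3g-1$ neighbors. The largest independent set of a ring, which we call its \emph{capacity}, has size $1$ for length three and size $2$ for length four.

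For $|\theta|\le1/4$, let $n_\theta$ be $(\frac12+\theta)n$ rounded to a multiple of $12g$. We take a left and a right system of rings, each with $n$ places. On the left, $n_\theta$ places lie in rings of length three. On the right, $n_\theta$ places lie in rings of length four. The total capacities of the two sides are
\[
\frac{(5-2\theta)n}{12g}+O(1)\qquad\text{and}\qquad\frac{(5+2\theta)n}{12g}+O(1).
\]
Assign the $n$ vertices to the left places and to the right places by two independent uniform bijections. Two vertices are adjacent in $G_\theta$ if their places are adjacent on some side. To form the adjacency list of a vertex, put its $6g-2\le d$ left and right neighbors in an independent uniform order and delete repetitions.

\begin{lemma}\label{lem:size}
With probability at least $1-g^{-2}$, every MIS $I$ of $G_\theta$ satisfies
\[
\frac{|I|}n=\frac{5-2|\theta|}{12g}+O\Big(\frac{\log g}{g^2}\Big).
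\]
\end{lemma}

\begin{proof}
Each side has $N=n/g$ groups. Let $z=\lceil6N\ln g/g\rceil$. A given set of $z$ left groups shares no vertex with a given set of $z$ right groups with probability at most $(1-z/N)^{zg}\le g^{-6z}$. There are at most $(eg)^{2z}$ such pairs of sets. So with probability at least $1-g^{-2}$, every such pair shares a vertex. Assume this.

The size of $I$ is at most the smaller of the two total capacities. Call a group \emph{vacant} if neither it nor the two groups next to it meet $I$. A ring that misses $I$ has all its groups vacant. A ring of length four with one vertex of $I$ has one vacant group. So on each side, $|I|$ is at least the total capacity minus the number of vacant groups.

By maximality, no vertex lies in vacant groups on both sides. Hence one side has fewer than $z$ vacant groups, and $|I|$ is at least the smaller capacity minus $z$.
\end{proof}

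\subsection{Simulating probes with few coins}
Let $\mu(\theta)$ be the probability that the algorithm answers ``yes'' when its first query is a uniform vertex of $G_\theta$. The algorithm is query oblivious, so with probability at least $1-1/n$ the vertices that would receive this answer form an MIS. By Lemma~\ref{lem:size},
\begin{equation}\label{eq:mu}
\mu(\theta)=\frac{5-2|\theta|}{12g}+O\Big(\frac{\log g}{g^2}\Big).
\end{equation}

\begin{lemma}\label{lem:coins}
Let $M=\lceil8q/\sqrt g+4\log g\rceil$. There is a function $f:\{-1,1\}^M\to[0,1]$ such that $\mu(\theta)=\E f(\xi_1,\dots,\xi_M)+O(g^{-4})$ for all $|\theta|\le1/4$, where the $\xi_i$ are independent signs of mean $2\theta$.
\end{lemma}

\begin{proof}
A vertex is \emph{seen} once it has been queried, named in a probe, or returned by a probe. Generate $G_\theta$ during the run: when a vertex is queried or named, expose its two rings with all their members, unless they are already exposed. At most $2q+2$ rings and $O(qg)$ vertices are exposed in total.

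Compare this with the following \emph{ideal} experiment. Each newly exposed ring gets its length from an independent sign of mean $2\theta$, where $+1$ means three on the left and four on the right. Its other members are new, unnamed vertices. A vertex gets a uniform unseen name when it is first returned. If the algorithm uses an unseen name, that name denotes a new vertex outside all exposed rings.

The two experiments can be coupled, except for three kinds of discrepancy.
\begin{itemize}
\item In the real experiment, the length of a new ring is that of a uniform unexposed place on its side. Its distribution is within $O(qg/n)$ of the ideal one.
\item The other members of the ring are uniform among the vertices not yet placed on that side. They include an exposed vertex with probability $O(qg^2/n)$.
\item Given the algorithm's view, the unseen names are exchangeable. So an unseen name used by the algorithm belongs to an exposed vertex with probability $O(qg/n)$.
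\end{itemize}
The coupling thus fails with probability $O(q^2g^2/n)=O(g^{-4})$.

We now simulate the ideal experiment exactly while reading few ring lengths. All degrees are $6g-2$. For each ring we store its seen members, each with an integer offset that determines its group modulo the length. A ring is \emph{open} once we have read its length.

Consider a probe to a new port of a vertex $v$. First choose the side of the entry, and whether it lies in the previous, the same or the next group. Each of these six options has probability proportional to the number of its entries not yet returned from the list of $v$. These numbers do not depend on any ring length. The answer must now be uniform among the unreturned entries of the chosen option. If the ring is open, we sample it directly. If the ring has at least $\sqrt g$ seen members, we open it and do the same.

Otherwise the ring has $j<\sqrt g$ seen members. Whatever its length, at most $j$ of the eligible entries are seen and at least $g-j$ are unseen. So the answer is a seen vertex with probability less than $1/\sqrt g$. Toss a coin that shows heads with probability $1/\sqrt g$. On tails, return a new vertex with the chosen offset. On heads, open the ring and answer from the residual distribution, so that the answer has the correct distribution overall.

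At most $q/(\sqrt g-1)\le2q/\sqrt g$ rings are opened because of their size. By the Chernoff bound, the number of heads exceeds $6q/\sqrt g+4\log g$ with probability at most $g^{-4}$. Use $\xi_i$ for the $i$th opened ring, and answer ``no'' if more than $M$ signs are needed. Let $f(\xi)$ be the probability of ``yes'' given the signs. Nothing else in the simulation depends on $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
The Fourier expansion of $f$ gives $\E f(\xi)=\sum_jc_j\theta^j$, where $c_j=2^j\sum_{|S|=j}\hat f(S)$. By Cauchy--Schwarz and Parseval, for $j\ge1$,
\[
|c_j|\le2^j\binom Mj^{1/2}\le\big(2\sqrt{eM/j}\big)^j.
\]
Let $D=\lceil2\log g\rceil\le M$ and $\theta_0=\frac14\sqrt{D/(eM)}$. For $|\theta|\le\theta_0$, the terms with $j>D$ have total absolute value at most $2^{-D}\le g^{-2}$. By~\eqref{eq:mu} and Lemma~\ref{lem:coins}, the polynomial
\[
P(\theta)=\frac52-6g\sum_{j\le D}c_j\theta^j
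\]
is within $O(\log g/g)$ of $|\theta|$ on $[-\theta_0,\theta_0]$. After rescaling, Fact~\ref{f:bern} gives $\theta_0/D=O(\log g/g)$. That is, $M=\Omega(g^2/\log^3g)$, and so $q=\Omega(g^{5/2}/\log^3g)$.
\end{proof}

\section{Concluding Remarks and Open Problems}
The memory in Theorem~\ref{thm:main} is within a constant factor of what is needed to write down one probe. The time is not settled. The exponents of $d$ and $\log n$ in our algorithm are large constants, and the best possible exponent of $d$, which is at least $5/2$, remains unknown even with unlimited memory. It is also open whether the random tape can be shortened to $O(\log n)$ bits. This would give a deterministic logarithmic-space algorithm for MIS in all graphs.

\begin{thebibliography}{99}\small
\bibitem{ARVX} N.~Alon, R.~Rubinfeld, S.~Vardi and N.~Xie. Space-efficient local computation algorithms. SODA 2012.
\bibitem{ABGS} A.~Azarmehr, S.~Behnezhad, A.~Ghafari and M.~Sudan. Lower bounds for non-adaptive local computation algorithms. FOCS 2025.
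\bibitem{Beck} J.~Beck. An algorithmic approach to the Lov\'asz local lemma. \emph{Random Structures and Algorithms} 2, 1991.
\bibitem{BR} M.~Bellare and J.~Rompel. Randomness-efficient oblivious sampling. FOCS 1994.
\bibitem{Ber} S.~Bernstein. Sur la meilleure approximation de $|x|$ par des polynomes de degr\'es donn\'es. \emph{Acta Mathematica} 37, 1914.
\bibitem{DMMR} M.~Dalirrooyfard, K.~Makarychev, S.~Mitrovi\'c and S.~Ramachandran. Randomized greedy MIS is fast at every node of a tree. arXiv:2611.10215, 2026.
\bibitem{EMR} G.~Even, M.~Medina and D.~Ron. Best of two local models: centralized local and distributed local algorithms. \emph{Information and Computation} 262, 2018.
\bibitem{Gha16} M.~Ghaffari. An improved distributed algorithm for maximal independent set. SODA 2016.
\bibitem{Gha22} M.~Ghaffari. Local computation of maximal independent set. FOCS 2022; arXiv:2210.01104.
\bibitem{GU} M.~Ghaffari and J.~Uitto. Sparsifying distributed algorithms with ramifications in massively parallel computation and centralized local computation. SODA 2019.
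\bibitem{GR} O.~Goldreich and D.~Ron. Property testing in bounded degree graphs. \emph{Algorithmica} 32, 2002.
\bibitem{KMNT} M.~Kapralov, S.~Mitrovi\'c, A.~Norouzi-Fard and J.~Tardos. Space efficient approximation to maximum matching size from uniform edge samples. SODA 2020.
\bibitem{LNS} O.~Lepski, A.~Nemirovski and V.~Spokoiny. On estimation of the $L_r$ norm of a regression function. \emph{Probability Theory and Related Fields} 113, 1999.
\bibitem{LRY} R.~Levi, R.~Rubinfeld and A.~Yodpinyanee. Local computation algorithms for graphs of non-constant degrees. \emph{Algorithmica} 77, 2017.
\bibitem{Lub} M.~Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM Journal on Computing} 15, 1986.
\bibitem{PR} M.~Parnas and D.~Ron. Approximating the minimum vertex cover in sublinear time and a connection to distributed algorithms. \emph{Theoretical Computer Science} 381, 2007.
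\bibitem{Rei} O.~Reingold. Undirected connectivity in log-space. \emph{Journal of the ACM} 55, 2008.
\bibitem{RV} O.~Reingold and S.~Vardi. New techniques and tighter bounds for local computation algorithms. \emph{Journal of Computer and System Sciences} 82, 2016.
\bibitem{RTVX} R.~Rubinfeld, G.~Tamir, S.~Vardi and N.~Xie. Fast local computation algorithms. ICS 2011; arXiv:1104.1377.
\bibitem{YYI} Y.~Yoshida, M.~Yamamoto and H.~Ito. An improved constant-time approximation algorithm for maximum matchings. STOC 2009.
\end{thebibliography}
\end{document}
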